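\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\PP{\mathbb P}
\def\CO{\mathcal O}
\def\CI{\mathcal I}
\def\CM{\mathcal M}
\def\tM{\tilde{\mathcal M}}
\def\CZ{\mathcal Z}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\title{Geography of cuspidal plane curves beyond Zariski's ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every equisingular stratum of irreducible plane curves of large
even degree~$d$ with between $(\frac16+\eps)d^2$ and $(\frac14-\eps)d^2$
cusps has at least $2^{\gamma d}$ connected and $2^{\gamma d^2}$ irreducible
components, where $\gamma=\gamma(\eps)>0$. Each of these strata also contains
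$\gamma d^2$ topologically distinct curves.
\end{abstract}

\maketitle

\section{Introduction}

We work over the complex numbers. All nodes and cusps are ordinary.

The subject of this paper is the equisingular deformation classification of
irreducible plane curves of large degree. Our main result concerns strata with
many moduli, about which one would expect the simplest answer. Once the number
of cusps exceeds Zariski's ratio $d^2\!/6$, \emph{every} such stratum of
cuspidal curves of even degree~$d$ falls into exponentially many deformation
classes (Theorem~\ref{th.main}).

The cases in which the classification is known look quite different.
Irreducible nodal curves of given degree and genus form one irreducible family
(Harris~\cite{Harris}). Greuel, Lossen, and Shustin~\cite{GLS} proved
irreducibility for curves with $\delta$ nodes and $\kappa$ cusps whenever
$\frac{25}2\delta+18\kappa<d^2$. Irreducible sextics were classified by Akyol
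and Degtyarev~\cite{AD}. A simple irreducible sextic is determined up to
deformation by its singularities and the dihedral quotients of its fundamental
group, and the exceptions to this rule have at most two moduli.

Reducible strata have been known since Zariski's six-cuspidal
sextics~\cite{Zariski}. His curves $f_{2p}^3+f_{3p}^2=0$, with $d^2\!/6$
cusps, are the source of the ratio in the title. Further series, with slightly
fewer cusps and abelian fundamental groups, appear in~\cite{GLS}. L\"onne and
Penegini~\cite{LP} used branch curves of surfaces of general type to construct
Zariski multiplets of subexponential size. Degtyarev~\cite{Degtyarev} found
strata with exponentially many components; his curves have a point of
multiplicity $d-3$. Vakil~\cite{Vakil} showed that strata of curves with nodes
and cusps can have arbitrary singularities. See~\cite{GLS.book,GS,RS} for
surveys and recent examples. All these results deal with strata designed for
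the purpose. They leave open the possibility that a typical stratum of positive
expected dimension is as tame as those of sextics. To our knowledge,
Theorem~\ref{th.main} is the first statement of this kind that covers all pairs
$(\delta,\kappa)$ in a region of positive density.

We replace the $K3$-surfaces of~\cite{AD} with triple planes. When the
Tschirnhausen bundle of a triple plane is very unstable, the surface contains a
distinguished divisor of small degree. We make this divisor contain $n$ triple
lines and $n$ simple lines that meet according to a prescribed bipartite graph.
The multiplicities force the lines to survive all deformations. Hence, the
graph is a deformation invariant, and there are about $2^{n^2/16}$ graphs at
our disposal. The construction uses only a small fraction of the available
parameters. The others are spent on additional singular points, which brings
the curve to any stratum in the range.

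\subsection{Contents of the paper}
The results are stated in \S\ref{S.results}. In \S\ref{S.triple}, we collect
the facts on triple planes and unstable bundles that we need. The invariance of
the graphs is proved in \S\ref{S.lines}, and the graphs are realized in
\S\ref{S.construction}. In \S\ref{S.outer}, we add the remaining singular
points and finish the proofs.

\section{Principal results}\label{S.results}

\subsection{Notation}
Let $\CM=\CM_d(\delta,\kappa)$ be the variety, with the reduced structure, of
irreducible plane curves of degree~$d$ whose singularities are $\delta$ nodes
and $\kappa$ cusps. Its connected components are the equisingular deformation
classes, and its \emph{expected dimension} is $\frac12d(d+3)-\delta-2\kappa$.
Two curves $C$, $C'$ have the same \emph{topological type} if the pairs
$(\PP^2,C)$ and $(\PP^2,C')$ are homeomorphic. The length of a finite
scheme~$W$ is denoted by~$|W|$.

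\subsection{Special curves}
A \emph{marking} of $C\in\CM$ is a conjugacy class of epimorphisms
$\pi_1(\PP^2\smallsetminus C)\to\mathbb S_3$. As in~\cite{AD}, a curve
admitting a marking is called \emph{$\mathbb D_6$-special}. Its degree is even,
and we write $d=2k$. A cusp of a marked curve is \emph{inner} if its local
fundamental group is mapped onto~$\mathbb S_3$. All other singular points are
\emph{outer}. Marked curves form a finite unramified covering $\tM\to\CM$,
possibly empty over some components.

\subsection{Statements}
Fix $\eps>0$ and consider the range
\begin{equation}\label{eq.range}
d\ \text{is even},\qquad
\bigl(\tfrac16+\eps\bigr)d^2\le\kappa\le\delta+\kappa\le
\bigl(\tfrac14-\eps\bigr)d^2.
\end{equation}
In the two theorems below, $\gamma>0$ and $d_0$ are constants depending only
on~$\eps$.

\begin{theorem}[see \S\ref{proof.main}]\label{th.main}
For all $d\ge d_0$ and all $\delta$, $\kappa$ satisfying~\eqref{eq.range}, the
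stratum $\CM_d(\delta,\kappa)$ has
\begin{enumerate}
\item at least $2^{\gamma d}$ connected components, and
\item at least $2^{\gamma d^2}$ irreducible components.
\end{enumerate}
These components can be chosen to consist of $\mathbb D_6$-special curves.
\end{theorem}

\begin{theorem}[see \S\ref{proof.main}]\label{th.top}
Under the same hypotheses, $\CM_d(\delta,\kappa)$ contains curves of at least
$\gamma d^2$ distinct topological types.
\end{theorem}

\begin{remark}
For $\delta=0$, both ends of the range are natural. If $\kappa<d^2\!/6$, the
fundamental group is abelian (Nori~\cite{Nori}), so that there are no special
curves. At $\kappa=d^2\!/4+O(d)$, the expected dimension vanishes. With nodes
allowed, \eqref{eq.range} covers asymptotically, as $\eps\to0$, one eighteenth
of the pairs $(\delta,\kappa)$ of nonnegative expected dimension.
\end{remark}

\begin{remark}
We make no claim about odd degrees or about the strata below Zariski's ratio,
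some of which are reducible~\cite{GLS}. Nor do we decide whether the exponent
$\gamma d$ in Theorem~\ref{th.main}(1) can be raised to $\gamma d^2$. The
restriction comes from Lemma~\ref{lem.thin} alone.
\end{remark}

\section{Triple planes}\label{S.triple}

\subsection{Cubic forms \textnormal{(see \cite{Miranda,CE})}}\label{s.cubic}
A marked curve~$C$ defines a normal triple covering $\pi\colon X\to\PP^2$. Over
an inner cusp, $X$ is given by $t^3+xt+y=0$. Over an outer node or cusp, it has
an unramified sheet and a singular point of type $\mathbf A_1$ or~$\mathbf A_2$,
respectively. These models have no moduli, so the surfaces~$X$ form a family
over~$\tM$ that is analytically trivial near each point of~$X$.

One has $\pi_*\CO_X=\CO\oplus E^\vee$, where $E$ is a rank two bundle with
$c_1(E)=k$. The surface $X$ is the zero set, in the bundle $\PP(E)$ of lines
in~$E$, of a cubic form $\eta\colon E\to(\det E)^2$. Conversely, a cubic form
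that vanishes identically on no fiber defines a triple covering with the same
bundle~$E$, ramified over the discriminant of~$\eta$.

We call $\eta$ \emph{regular} at a point $P\in\PP^2$ in the following three
cases:
\begin{itemize}
\item $\eta_P$ has three distinct roots;
\item $\eta_P$ has a double and a simple root, and $X$ is smooth over~$P$;
\item $\eta_P$ has a triple root, and the coefficients $p$, $q$ of the reduced
equation $t^3+pt+q=0$ are local coordinates at~$P$.
\end{itemize}
Accordingly, $P$ is outside the discriminant, a smooth point of it, or an inner
cusp. Regularity depends only on the $1$-jet of~$\eta$ at~$P$.

Let $H$ be the pull-back of a line and $R:=K_X+3H$, so that $H^2=3$ and
$R\cdot H=d$. Degrees of curves in~$X$ are taken with respect to~$H$. A
\emph{line} is a curve of degree one. It projects isomorphically to a line
in~$\PP^2$. If a line~$L$ lies in the smooth part of~$X$, adjunction gives
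$R\cdot L=1-L^2$.

The bundle $\CO_X(R)$ is the quotient of $\pi^*E$ by the tautological
subbundle. Hence, a nonzero section $s\in H^0(E(-b))$ defines a divisor
\[
\Gamma_s:=\{[v]\in X\mid s\wedge v=0\}\in|R-bH|.
\]
Away from the zeros of~$s$, it projects isomorphically to the plane curve
$\eta(s)=0$. In particular, if $s$ has finitely many zeros, distinct components
of $\Gamma_s$ have distinct images in~$\PP^2$.

\subsection{Inner cusps}
The first part of the next lemma is well known, cf.\ \cite{Miranda,Nori}. The
second part is Plotkin's averaging argument from coding theory.

\begin{lemma}\label{lem.inner}
A marked curve has $3c_2(E)\ge d^2\!/6$ inner cusps. A curve with at most
$(\frac14-\eps)d^2$ cusps has at most $1/(8\eps)$ markings.
\end{lemma}

\begin{proof}
Extend $R$ to $\PP(E)$ as the class of the quotient bundle, so that
$R(kH-R)=c_2(E)$. The inner cusps are the common zeros, all simple, of $\eta$
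and its first two vertical derivatives. Their number is
$w=(3R-kH)R(kH-R)=3c_2(E)$. On~$X$ one finds $R^2=2k^2-w$, and the Hodge index
inequality $3R^2\le d^2$ gives $w\ge d^2\!/6$.

The markings are the pairs $\pm\xi$ of nonzero classes in the first cohomology
of $\PP^2\smallsetminus C$ with coefficients in~$\mathbb F_3$, twisted by the
sign character. Let $r$ be the dimension of this space. Restriction to a cusp
is a linear functional, which is nonzero on~$\xi$ if and only if the cusp is
inner. Summing over all~$\xi$, we get
$(3^r-1)d^2\!/6\le\frac23\cdot3^r\kappa$. Thus, $3^r\le1/(4\eps)$.
\end{proof}

\subsection{Unstable bundles}
In general, an unstable bundle can be deformed to a less unstable one, see
Str\o mme~\cite{Stromme}. We need a condition that prevents this. Let $a$, $b$
be positive integers with $b-a\ge\frac{99}{100}a$. Call a finite scheme
$W\subset\PP^2$ \emph{thin} if $|W|\le a^2\!/100$ and, for each curve~$D$, the
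sum of the lengths of~$W$ at the points of~$D$ is at most $\frac34a\deg D$.

\begin{lemma}\label{lem.section}
Let $E_z$ be a family of rank two bundles over a disk, with $c_1=a+b$. If the
zero scheme~$W$ of a section $s\in H^0(E_0(-b))$ is thin, then $s$ extends to a
family of sections $s_z\in H^0(E_z(-b))$ for small~$z$.
\end{lemma}

\begin{proof}
From the exact sequence
\begin{equation}\label{eq.Serre}
0\to\CO(b)\xrightarrow{\,s\,}E_0\to\CI_W(a)\to0
\end{equation}
we have $c_2=ab+|W|$, and therefore $c_1^2-4c_2=(b-a)^2-4|W|>0$. By the
Schwarzenberger--Bogomolov inequality, no bundle $E_z$ is semistable. Let $j$
be the least integer such that $H^0(E_z(j-b))\ne0$ for all small~$z$. Then
$j<\frac12(b-a)$. For each $i\ge j$ there is a family of sections of $E_z(i-b)$
that is nonzero at $z=0$: divide any nonzero family by a power of~$z$. If
$j\le0$, take $i=0$. We are done in this case, as $s$ spans $H^0(E_0(-b))$.

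Assume that $j>0$, and let $s'_z$ be such a family for $i=j$. By the minimality
of~$j$, the section $s'_z$ has finitely many zeros for small $z\ne0$. Their
number is
\[
c_2(E_z(j-b))=|W|-j(b-a-j).
\]
Since it is nonnegative, $j\le2|W|/(b-a)<a/40$. By~\eqref{eq.Serre}, we have
$s'_0=gs$, where $g$ is a form of degree~$j$. The zeros of~$s$ outside the
curve $g=0$ are isolated zeros of $s'_0$, so they persist with their
multiplicities. As $W$ is thin, it follows that $b-a-j\le\frac34a$, which is a
contradiction.
\end{proof}

\section{Configurations of lines}\label{S.lines}

\subsection{The numerical data}\label{s.data}
Fix an integer $m\ge1$ and let $n:=4m$. Define $c$, $a$, and~$b$ by
\[
40n\le c<40n+3,\quad c\equiv-k\bmod3,\qquad
a:=\tfrac13(k+c),\qquad b:=k-a=2a-c.
\]
From now on, we assume that $100c\le a$.

Let $\Lambda\subset\{1,\dots,n\}^2$ be a bipartite graph, regarded as a
$(0,1)$-matrix with row sums~$\lambda_i$ and column sums~$\mu_j$. We call
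$\Lambda$ \emph{admissible} if all these sums are congruent to $1-b\bmod4$. To
produce such graphs, divide the matrix into $(4\times4)$-blocks. Fix the
diagonal blocks so that their row and column sums have the required residue,
and fill each of the other blocks entirely with zeros or entirely with ones.
This gives $2^{m(m-1)}$ admissible graphs, on which the number of edges
$|\Lambda|$ takes $m(m-1)+1$ values.

For an admissible graph, introduce the integers
\begin{equation}\label{eq.omega}
r_i:=\tfrac14(b+\lambda_i+3)\le\tfrac12a,\qquad
\omega_\Lambda:=2n(c-4n)+\sum_ir_i\le na.
\end{equation}

\begin{definition}\label{def.Z}
Let $\CZ_\Lambda\subset\tM$ be the set of marked curves such that
$c_2(E)=ab+\omega_\Lambda$, $H^0(E(-b))\ne0$, and the smooth part of~$X$
contains lines $L_1,\dots,L_n$, $M_1,\dots,M_n$ with the following properties:
\begin{enumerate}
\item $L_i\cdot M_j=1$ if $(i,j)\in\Lambda$, and all other pairs of lines are
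disjoint;
\item $L_i^2=1-r_i$ and $M_j^2=\frac12(1-b-3\mu_j)$.
\end{enumerate}
\end{definition}

Put $\Gamma':=3\sum L_i+\sum M_j$. Given~(1), condition~(2) is equivalent, by
adjunction, to the requirement that $R-bH-\Gamma'$ be orthogonal to all $2n$
lines. Note that the self-intersections in~(2) are less than $-2c$.

\begin{lemma}\label{lem.structure}
For a curve in $\CZ_\Lambda$, a nonzero section $s\in H^0(E(-b))$ has finitely
many zeros and is unique up to a factor. One has $\Gamma_s=\Gamma'+\Gamma''$,
where $\Gamma''$ is effective and disjoint from~$\Gamma'$. Each point of $\tM$
belongs to at most $c^{2n}$ of the sets $\CZ_\Lambda$.
\end{lemma}

\begin{proof}
Write $s=gs_1$, where $g$ is a form of degree $j\ge0$ and $s_1$ has finitely
many zeros. The divisor $\Gamma_1:=\Gamma_{s_1}$ has degree $c-3j$. Let $L$ be
one of the $2n$ lines. Then $\Gamma_1\cdot L=\Gamma'\cdot L-j<0$, so that $L$
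is a component of~$\Gamma_1$. No other component lies over $\pi(L)$; hence, the
other components contribute between $0$ and~$c$ to $\Gamma_1\cdot L$. The other
components of~$\Gamma'$ contribute between $0$ and $3n$ to $\Gamma'\cdot L$.
Since $L^2<-2c$, the line has the same multiplicity in $\Gamma_1$
and~$\Gamma'$.

Thus, $\Gamma'':=\Gamma_1-\Gamma'$ is effective, contains none of the lines,
and has $\Gamma''\cdot L=-j$. It follows that $j=0$ and $\Gamma''$ is disjoint
from~$\Gamma'$. The uniqueness of~$s$ follows from~\eqref{eq.Serre}. Finally,
$\Lambda$ is determined by a choice of $2n$ among the at most $c$ components
of~$\Gamma_s$.
\end{proof}

\subsection{Degenerations}

\begin{lemma}\label{lem.closed}
The set $\CZ_\Lambda$ is a closed analytic subset of $\tM$.
\end{lemma}

\begin{proof}
The class $c_2$ is locally constant, $h^0$ is upper semicontinuous, and the
relative space of $2n$-tuples of lines is proper over~$\tM$. In this space, the
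conditions of Definition~\ref{def.Z} define the complement of a closed analytic
subset. So it suffices to show that they pass to the limit in a family over a
disk.

Resolve the singular points simultaneously. The limit of a line contained in
the smooth part is a divisor orthogonal to all exceptional curves. As the
singularities are rational, it is the pull-back of a Cartier divisor on the
central surface~$X_0$. This Cartier divisor has degree one, so it is a smooth
curve, and $X_0$ is smooth along it. All intersection numbers are preserved.
The limit lines are distinct because their squares are negative.
\end{proof}

\subsection{Perturbations}

\begin{proposition}\label{prop.open}
If the zero scheme of~$s$ is thin at a point of $\CZ_\Lambda$, then
$\CZ_\Lambda$ contains a neighborhood of this point in $\tM$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.closed}, it is enough to consider a family $X_z$ over a disk
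centered at the given point. By Lemma~\ref{lem.section}, the section~$s$
extends, and so does the divisor~$\Gamma_s$. Being a union of connected
components of~$\Gamma_s$, the divisor $\Gamma'$ extends to a flat family of
divisors $\Gamma'_z$ in the smooth parts of~$X_z$. After a base change, the
components of $\Gamma'_z$, $z\ne0$, also form families.

Let $I$ be the set of indices~$i$ such that $L_i$ is not the limit of a family
of lines $L_{i,z}\subset X_z$. If $i\notin I$, then
$(\Gamma'_z-pL_{i,z})\cdot L_{i,z}<0$ for $p=0,1,2$, so that
$3L_{i,z}\le\Gamma'_z$. Hence,
\[
\Theta_z:=\Gamma'_z-3\sum_{i\notin I}L_{i,z}
\]
is an effective divisor, with the limit $\Theta_0=3\sum_{i\in I}L_i+\sum_jM_j$.

The divisor $\Theta_z$, $z\ne0$, is reduced. Indeed, the limit of a multiple
component would be a connected divisor~$Z$ with $2Z\le\Theta_0$. This means
that $Z=L_i$ with $i\in I$, contrary to the choice of~$I$. Therefore,
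\[
\chi(\CO_{\Theta_z})\le h^0(\CO_{\Theta_z})\le\deg\Theta_z=3|I|+n.
\]
On the other hand, by adjunction,
\[
\chi(\CO_{\Theta_z})=-\tfrac12\Theta_0\cdot(\Theta_0+K_X)
 =n+3\sum_{i\in I}(1-L_i^2-\lambda_i).
\]
Since $-L_i^2>\lambda_i$, we conclude that $I=\varnothing$. Now $\Theta_z$ is a
deformation of the smooth curve $\sum M_j$, so the lines $M_j$ extend as well.
\end{proof}

\subsection{The distribution of the zeros}
To obtain connected components, we have to apply Proposition~\ref{prop.open} at
all points of $\CZ_\Lambda$, however degenerate the divisor $\Gamma''$ may be.

\begin{lemma}\label{lem.thin}
If $c^2\le a$, the zero scheme~$W$ of~$s$ is thin at each point
of~$\CZ_\Lambda$. Hence, $\CZ_\Lambda$ is a union of connected components
of~$\tM$.
\end{lemma}

\begin{proof}
Let $L=L_i$, $\ell:=\pi(L)$, $Q:=\pi^*\ell-L$, and $\Gamma^*:=\Gamma_s-3L$. As
$\ell\not\subset C$, the curve $\pi^*\ell$ is reduced. Thus, $Q$ is a double
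covering of~$\ell$ having no common components with~$\Gamma_s$, and
$\Gamma^*\cdot Q\le\Gamma^*\cdot H\le c$. The line $L$ corresponds to a
subbundle of $E|_\ell$ of degree $k-r_i$ containing~$s$. Hence,
$s|_\ell=\sigma v$, where $v$ has no zeros and $\deg\sigma=a-r_i\ge r_i$. The
equation $v\wedge\cdot=0$ cuts out $L$ in $\PP(E|_\ell)$. Restricting
$\Gamma_s$ to~$Q$, we obtain
\[
\pi^*(\operatorname{div}\sigma)|_Q=2L|_Q+\Gamma^*|_Q.
\]

For $P\in\ell$, let $e_P$ be the part of $\Gamma^*\cdot Q$ concentrated
over~$P$. We claim that $\ord_P\sigma\le1+e_P$. This is immediate if $Q$ has a
point over~$P$ that is not in~$L$. Otherwise, $P$ is an inner cusp. In the
model $t^3+xt+y=0$, the line $L$ is a graph $t=\varphi(x)$, $\varphi(0)=0$, and
$Q$ is given by $t^2+t\varphi+\varphi^2+x=0$. These curves meet transversally,
so that $2\ord_P\sigma=2+e_P$. This proves the claim. It follows that $\sigma$
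has at least $r_i-c$ distinct zeros.

The lines $\pi(L_i)$ are distinct. On each of them, choose $r_i-2c$ zeros
of~$s$ that lie on none of the others. Since $|W|=\omega_\Lambda$, the length
not accounted for by the chosen points is at most $4nc\le a/10$. A curve of
degree~$j$ contains at most $j(\frac12a+n)$ chosen points. Hence, $W$ is thin.
\end{proof}

\section{Realization of the graphs}\label{S.construction}

Fix an admissible graph~$\Lambda$. We construct first the plane curve
$f=\eta(s)$, then the bundle~$E$, and then the form~$\eta$. The following
elementary fact is used several times.

\begin{lemma}\label{lem.interpolation}
Let $Z$ be a finite scheme supported on $q$ lines $l_i=0$. Assume that, at the
points of the $i$-th line, $Z$ is contained in a complete intersection
$l_i^6=B_i=0$ with $\deg B_i\le e$. Then $H^1(\CI_Z(p))=0$ for $p\ge e+6q$.
\end{lemma}

\begin{proof}
Let $Z_i$ be the part of $Z$ supported on the $i$-th line but on none of the
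previous ones. Forms of any degree at least $e+4$ surject onto $\CO_{Z_i}$. The
product $l_1^6\cdots l_{i-1}^6$ is invertible on~$Z_i$ and vanishes on
$Z_1,\dots,Z_{i-1}$. Hence, the values on $Z_1,\dots,Z_q$ can be prescribed one
after another.
\end{proof}

\subsection{The plane curve}\label{s.curve}
Take $2n$ linear forms $\ell_i$, $\ell'_j$ in general position. Let $F$ run
over the forms $\ell_i^3$ and $\ell'_j$, and put $G:=\prod F$, so that
$\deg G=4n$. Call the pairs $\{\ell_i^3,\ell'_j\}$, $(i,j)\in\Lambda$,
\emph{linked}, and all other pairs of distinct factors \emph{separated}. Let
$F^*$ be the product of the factors separated from~$F$. Its degree is
$4n-3-\lambda_i$ for $F=\ell_i^3$ and $4n-1-3\mu_j$ for $F=\ell'_j$. In both
cases, it has the same parity as~$c$.

Choose forms $P_F$ of degree $\frac12(c-4n-\deg F^*)\ge16n$ so that
\begin{itemize}
\item on the line underlying $F$, the zeros of $P_F$ are simple and lie on no
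other line;
\item $P_F^2F^*=P_{F'}^2F'^*$ on the scheme $F=F'=0$ for each linked pair.
\end{itemize}
To do so, take the forms $P_{\ell_i^3}$ generic. After square roots of units
are extracted, the second condition prescribes an invertible value of
$P_{\ell'_j}$ on a subscheme of length at most $3n$ of the line $\ell'_j=0$. A
generic solution satisfies the first condition.

For a separated pair, both $P_F^2F^*$ and $P_{F'}^2F'^*$ vanish on $F=F'=0$.
Hence, the sections $P_F^2F^*$ on the curves $F=0$ glue to a section on the
curve $G=0$. Lift it to a form~$N$ of degree $c-4n$. Adding a multiple of~$G$,
we can achieve that $N\in(F,P_F)^2$ at all points $F=P_F=0$. Indeed, this
prescribes the values of a form of degree $c-8n$ on the schemes $F=P_F=0$, and
Lemma~\ref{lem.interpolation} applies. Next, add a generic multiple of~$G^2$.
Then, at each of these points, $N$ is a nondegenerate quadratic form in
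$(F,P_F)$, and the curve $N=0$ is smooth outside $G=0$.

Put $f:=GN$; this is a form of degree~$c$. Let $W_0$ be the union of the
schemes $F=P_F=0$ and of the schemes $F=F'=0$ for all separated pairs. Then
\[
|W_0|=\sum_F\deg F\cdot\bigl(\deg P_F+\tfrac12\deg F^*\bigr)=2n(c-4n).
\]
The curves $N=0$ and $G=0$ meet only at the points of~$W_0$. At the crossing of
a separated pair, $N$ is a combination of $F$ and~$F'$ with invertible
coefficients. Thus, at each point of~$W_0$, the ideal of $W_0$ has generators
$(u,v)=(F,P_F)$ or $(F,F')$ such that
\begin{equation}\label{eq.local}
f=u\,q(u,v),
\end{equation}
where $q$ is a quadratic form with holomorphic coefficients and the cubic
$U\,q(U,V)$ has distinct roots. The trace of $W_0$ on the line $\ell_i=0$ is
given by a binary form~$\sigma_i$ of degree $\frac12(c-3-\lambda_i)=a-2r_i$.

\subsection{The bundle}\label{s.bundle}
We need one more piece of notation. Let $E$ be a bundle with
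$\det E=\CO(k)$, let $s\in H^0(E(-b))$, and let $\eta$ be a cubic form. At the
points where $\eta(s)=0$ and $s\ne0$, put
\[
\eta':=d\eta_s(\bar s),\quad\text{where}\quad s\wedge\bar s=1.
\]
This is a section of $\CO(a)$ independent of the choice of~$\bar s$. It is
nonzero if and only if $s$ is a simple root. Suppose that $s=(u,v)$ in a
unimodular frame and $\eta=\sum e_pU^{3-p}V^p$. Then, on a curve where
$u=\eta(s)=0$, one has $\eta'=\pm e_2v$.

Trivialize $\CO(1)$ near $W_0$. At a point of $W_0$ on the line $\ell_i=0$,
apply this formula to $s=(u,v)$ and the local form $\eta=U\,q(U,V)$, with the
roles of $u$ and $v$ interchanged if $v=\ell_i^3$. As the roots are distinct,
the result is $\vartheta\sigma_i$, where $\vartheta$ is a unit. Choose a form
$\rho_i$ of degree~$r_i$ so that
\begin{equation}\label{eq.rho}
\rho_i^2\equiv\vartheta\bmod\sigma_i
\end{equation}
on the line at all these points. Since $r_i>2c$, we can assume that the zeros
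of $\rho_i$ on the line are simple and lie on no other component of $f=0$. Let
$W_1$ be the reduced scheme of all these zeros, $i=1,\dots,n$, and put
$W:=W_0\cup W_1$. Then $|W|=\omega_\Lambda$, and $G$ vanishes on~$W$.

The scheme $W$ is thin. Indeed, it is supported on $2n$ lines, its total length
at the points of any one of them is at most $\frac12a+\frac32c$, and its length
at each point is at most~$9$. Hence, a curve of degree~$j$ carries at most
$j(\frac12a+\frac32c+18n)$.

Since $H^1(\CO(b-a))=H^2(\CO(b-a))=0$, an extension of $\CI_W(a)$ by $\CO(b)$
can be prescribed arbitrarily near~$W$ (Serre's construction, see~\cite{OSS}).
Using the Koszul extensions, we obtain a bundle~$E$ with $c_1=k$ and
$c_2=ab+\omega_\Lambda$, and a section $s\in H^0(E(-b))$ with the zero
scheme~$W$. Near each point of~$W_0$, there is a unimodular frame in which
$s=(u,v)$.

\subsection{The cubic form}

\begin{proposition}\label{prop.eta}
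There is a cubic form $\eta$ on~$E$ such that $\eta(s)=f$ and $\eta$ is regular
at all points of the curve $f=0$.
\end{proposition}

\begin{proof}
We first solve the equations
\begin{equation}\label{eq.eta}
\eta(s)=f,\qquad
\eta'=\rho_i^2\sigma_i\quad\text{on $\{\ell_i=0\}\smallsetminus W$, for all~$i$}.
\end{equation}
Since $W$ is a local complete intersection, the local cubic forms vanishing
on~$s$ are the products $(s\wedge\cdot)\,\theta$, where $\theta$ is a quadratic
form. Adding such a product changes $\eta'$ by $\theta(s)$, which is an
arbitrary local section of $\CI_W^2(a)$.

The equations are solvable locally. This is clear outside~$W$. At a point
of~$W_0$, the form $U\,q(U,V)$ satisfies the first equation.
By~\eqref{eq.rho}, it satisfies the second one modulo~$\sigma_i^2$, on each of
the one or two lines involved. The errors are removed by adding multiples
of~$v^2$ and~$u^2$ to~$\eta'$. At a point of~$W_1$, choose coordinates and a
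frame so that $\ell_i=x$ and $s=(x,y)$. Then $f=\varphi x^3$, where $\varphi$
is a unit, and $\rho_i^2\sigma_i$ has order two. A solution is
$\varphi U^3+\psi\,(yU-xV)V^2$ for a suitable unit~$\psi$.

The local solutions form a torsor under a sheaf~$\mathcal K$. Filtering it by
the powers of $s\wedge\cdot$, we get the quotients
\[
\mathcal J(a-n),\quad\CI_W(b),\quad\CO(2b-a),\qquad
\text{where}\quad\mathcal J:=(\CI_W^2:\ell_1\cdots\ell_n).
\]
The ideal $\mathcal J$ contains $\CI_W^2$ and is maximal at the points
of~$W_1$. Apply Lemma~\ref{lem.interpolation}, with $B=(P_FF^*)^2\rho_i$ for
$F=\ell_i^3$ and $B=(P_FF^*)^2$ for $F=\ell'_j$. It shows that $\mathcal J$ and
$\CI_W$ have no $H^1$ in degrees at least $\frac12a+3c$. Hence,
$H^1(\mathcal K)=0$, and \eqref{eq.eta} has a global solution.

Any solution is regular at the points of~$W$. At a point of~$W_0$, the cubic
$\eta_P$ is determined by $\eta(s)$, so it has distinct roots
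by~\eqref{eq.local}. At a point of~$W_1$, write $\eta=\sum e_pU^{3-p}V^p$. The
equation $\eta(s)=\varphi x^3$ shows that $e_0$ is a unit, $e_1$, $e_2$, $e_3$
vanish at the origin, $e_3=xe$, and $e_2\equiv-ye\bmod x$. As $\eta'$ has order
two, $e$ is a unit. Thus, $(e_2,e_3)$ are local coordinates, and so are the
coefficients of the reduced equation.

It remains to consider the set $\{f=0\}\smallsetminus W$. The singular points
of $f=0$ in this set lie on the lines $\ell_i=0$, where $\eta'\ne0$. Hence, the
surface $\eta=0$ is smooth at all points~$[s]$ over this set. Each component of
$f=0$ passes through a point of~$W_0$, so $\eta'$ has finitely many zeros. A
triple root can occur only at these zeros. Now add to $\eta$ a generic global
form divisible by $(s\wedge\cdot)^2$; this preserves~\eqref{eq.eta}. By
Lemma~\ref{lem.interpolation}, applied to $W$ and one extra point, $\CI_W(b)$
is generated by its sections outside~$W$. So the triple roots in question
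disappear. By Bertini's theorem, the surface is also smooth outside the locus
$s\wedge\cdot=0$.
\end{proof}

\begin{lemma}\label{lem.realize}
Suppose that a cubic form $\eta$ on~$E$ has the properties stated in
Proposition~\ref{prop.eta} and defines a point of $\tM$. Then this point is
interior to~$\CZ_\Lambda$.
\end{lemma}

\begin{proof}
The surface $X$ is smooth along $\Gamma_s$. Let $L_i$ and $M_j$ be the
components of $\Gamma_s$ over $\ell_i=0$ and $\ell'_j=0$. They are lines, of
multiplicity $3$ and~$1$, respectively. Outside~$W$, the divisor $\Gamma_s$ is
isomorphic to the curve $f=0$. There, our lines meet other components only at
the crossings of the linked pairs, and they do so transversally. Only one
component passes over a point of~$W_1$.

Near a point of~$W_0$, the form $\eta$ splits into linear factors $g_1g_2g_3$.
The surface has three disjoint sheets, and $\Gamma_s$ is given by $g_p(s)=0$ on
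the $p$-th sheet. Any two of the functions $g_p(s)$ generate $\CI_W$. In
particular, they are pairwise coprime, and each factor~$F$ vanishing at the
point divides one of them. The quotient is a unit, as both functions are
minimal generators of~$\CI_W$. Hence, the line over $F=0$ is the only component
of $\Gamma_s$ in its sheet.

We have proved condition~(1) of Definition~\ref{def.Z} and shown that
$\Gamma_s-\Gamma'$ is disjoint from~$\Gamma'$, which implies~(2). Since $W$ is
thin, Proposition~\ref{prop.open} applies.
\end{proof}

\section{Outer singularities}\label{S.outer}

\subsection{A model surface}
We say that a set of isolated singular points of a hypersurface is
\emph{independent} with respect to a space of variations of its equation if
this space maps onto the sum of the Tjurina algebras of the points. This is an
open condition. It means that the map to the product of the versal deformation
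spaces is a submersion. We use the following existence theorem.

\begin{theorem}[Shustin~\cite{Shustin}, see also
{\cite[\S4.5]{GLS.book}}]\label{th.Shustin}
For each~$e$, there is a plane curve of degree~$e$ whose singular points are
$\frac14e^2-O(e)$ cusps, independent with respect to the forms of degree~$e$.
\end{theorem}

Consider the surfaces
\begin{equation}\label{eq.model}
\Phi:=t^3+\alpha_1t^2+\alpha_2t+\alpha_3=0
\end{equation}
in the total space of $\CO_{\PP^2}(h)$, where $\alpha_i$ is a form of
degree~$ih$. The proof of the next lemma is a simple instance of the
Viro--Shustin patchworking.

\begin{lemma}\label{lem.model}
There is a surface~\eqref{eq.model} having, possibly among other singularities,
$3h^2-O(h)$ points of type $\mathbf A_2$ that are independent with respect to
the variations of $(\alpha_2,\alpha_3)$. At these points, $\Phi_{tt}\ne0$.
\end{lemma}

\begin{proof}
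Let $\Delta=0$ be a curve of degree $2h$ given by Theorem~\ref{th.Shustin}. For
a generic form~$\alpha_1$, put $\alpha_2:=\frac14(\alpha_1^2-\Delta)$. The
curve $Y:=\{\alpha_2=0\}$ is smooth, of genus $2h^2-3h+1$.

No translate of the theta divisor $\Theta$ contains all $3$-torsion points of
the Jacobian of~$Y$. Indeed, the theta group acts irreducibly on
$H^0([3]^*\Theta)$, see~\cite{Mumford}. Hence, the base point free system
$|[3]^*\Theta|$ is spanned by the divisors $[3]^*(\Theta+\tau)$, $3\tau=0$, and
the divisors $\Theta+\tau$ have no common point. Since
$\deg\CO_Y(h-1)\ge2h^2-3h$, we can find a line bundle~$\tau$ with
$\tau^3\cong\CO_Y$ and $H^1(\tau(h-1))=0$. Then $\tau(h)$ is nonspecial and
generated by its sections. Take a reduced divisor $D\in|\tau(h)|$ disjoint from
$\alpha_1=0$. It consists of $2h^2$ points. There is a form $\alpha_3$ cutting
out $3D$ on~$Y$. Since $\CO_Y(3h)(-2D)\cong\tau(h)$, the forms of degree $3h$
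surject onto~$\CO_{2D}$.

Consider the polynomial $t^3+\alpha_1t^2+\alpha_2t+z\alpha_3$ for small~$z$. As
$z\to0$, it tends to $t(t^2+\alpha_1t+\alpha_2)$. This surface has
$\mathbf A_2$ points at $t=-\frac12\alpha_1\ne0$ over the $h^2-O(h)$ cusps
of~$\Delta$. They are independent with respect to~$\alpha_2$.

After the substitution $t=zt'$ and division by~$z$, the same polynomial tends
to $\alpha_2t'+\alpha_3$. Near a point of~$D$, in suitable coordinates, this is
$y(t'+\varphi)+x^3$. It has an $\mathbf A_2$ point with the Tjurina ideal
$(y,t'+\varphi,x^2)$. These $2h^2$ points are independent with respect
to~$\alpha_3$.

The map from the triples $(\alpha_2,\alpha_3,z)$ to the product of the versal
deformation spaces of both groups of points is holomorphic near $z=0$. At
$z=0$, its differential in $(\alpha_2,\alpha_3)$ is block triangular, hence
onto. By the implicit function theorem, for small $z\ne0$ we can adjust
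$(\alpha_2,\alpha_3)$ so that all these points persist and remain independent.
The value of $\Phi_{tt}$ is close to $-\alpha_1\ne0$ for the first group and to
$2\alpha_1\ne0$ for the second.
\end{proof}

\subsection{Reaching a given stratum}
Decreasing $\eps$ if necessary, assume that $\eps\le1/150$. Then the inequality
$c\le\frac14\eps d$ implies that $100c\le a$.

\begin{proposition}\label{prop.exist}
Let $d$ be large, let $\delta$, $\kappa$ satisfy~\eqref{eq.range}, and let
$c\le\frac14\eps d$. Then, for each admissible graph~$\Lambda$, the set
$\CZ_\Lambda\subset\tM_d(\delta,\kappa)$ has an interior point.
\end{proposition}

\begin{proof}
Take $E$, $s$, and $\eta$ from \S\ref{S.construction}. The number of inner
cusps is going to be $w:=3c_2(E)=3ab+3\omega_\Lambda$. One has
\[
\tfrac16d^2\le w\le\tfrac16d^2+\tfrac15cd\le\kappa.
\]
Thus, we have to create $\delta$ nodes and $\kappa-w\ge0$ outer cusps, at most
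$(\frac1{12}-\eps)d^2$ points altogether.

By~\eqref{eq.Serre}, there is a section $s'\in H^0(E(4n-a))$ with
$s\wedge s'=G$. Put $h:=a-2c-8n\ge\frac16d-2c$. For arbitrary forms $\alpha_i$
of degree~$ih$, consider the cubic form
\[
\tilde\eta:=\eta+f^2\alpha_1\,(s\wedge\cdot)(s'\wedge\cdot)^2
 -f^3G^3\alpha_2\,(s\wedge\cdot)^2(s'\wedge\cdot)
 +f^4G^6\alpha_3\,(s\wedge\cdot)^3.
\]
We have $\tilde\eta(s)=f$ and $\tilde\eta\equiv\eta\bmod f^2$. Hence,
$\tilde\eta$ is regular along $f=0$. Outside this curve,
\[
f^{-4}G^{-9}\,\tilde\eta(fG^3t\,s+s')=t^3+\sum_{i=1}^3(\alpha_i+\beta_i)t^{3-i},
\]
where $\beta_i$ are fixed rational sections with poles on $f=0$. Rescaling $t$
and the forms~$\alpha_i$, we can replace $\beta_i$ with $z^i\beta_i$ for any
$z\ne0$. Thus, over a compact part of $\{f\ne0\}$, we obtain arbitrarily small
perturbations of all surfaces~\eqref{eq.model}.

Apply Lemma~\ref{lem.model} with $h-1$ in place of~$h$. It provides at least
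$\frac1{12}d^2-2cd-O(d)$ points of type~$\mathbf A_2$, which is more than we
need. After a generic projective transformation, none of them lies over $f=0$.
Multiply $\alpha_i$ by $l^i$, where $l$ is a generic linear form. This gives a
surface~\eqref{eq.model} with the parameter~$h$. Its chosen points are
independent with respect to a space~$V$ of variations of $(\alpha_2,\alpha_3)$,
all divisible by~$l^2$.

Fix $\alpha_1$ and a small $z\ne0$. By independence, we can keep $\kappa-w$ of
the chosen points and perturb $\delta$ others to~$\mathbf A_1$, imposing no
conditions on the rest. The nearby pairs $(\alpha_2,\alpha_3)$ with these
singularities form a nonempty manifold~$\mathcal F$. Its tangent space consists
of the variations that vanish in the Tjurina algebras of the $\delta+\kappa-w$
assigned points. As $\Phi_{tt}\ne0$, these points give outer cusps and nodes of
the discriminant. Their projections are distinct, since a cubic has at most one
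multiple root.

Let $P\in\{f\ne0\}$ be a point other than these projections. Take a linear
form~$l'$ vanishing at $P$ but at none of the projections. The variations in
$(l'/l)^2V$ have zero $1$-jet at~$P$, and they still surject onto the Tjurina
algebras. Hence, the tangent space to $\mathcal F$ surjects onto the $1$-jets
of $(\alpha_2,\alpha_3)$ at~$P$. The nonregular $1$-jets have codimension
three. By Sard's theorem, for almost every member of~$\mathcal F$ the form
$\tilde\eta$ is regular at all such points~$P$. Its discriminant~$C$ is then a
curve of degree~$d$ with $\delta$ nodes and $\kappa-w$ outer cusps. By the
Chern class computation in Lemma~\ref{lem.inner}, its only other singularities
are $w$ inner cusps.

The curve $C$ is irreducible. Indeed, the variations of the discriminant
induced by $(\alpha_2,\alpha_3)$ are divisible by~$f^2$, and they take
arbitrary values at the nodes. Hence, the nodes impose independent conditions
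on the forms of degree $d-2c\le d-3$. If $C$ were a union $C_1\cup C_2$, the
nodes $C_1\cap C_2$ would contradict the Cayley--Bacharach theorem.

Finally, the surface $\tilde\eta=0$ is normal, and it is connected because
$H^0(E^\vee)=0$. Its monodromy group is transitive and generated by
transpositions, so it is~$\mathbb S_3$. Thus, $\tilde\eta$ defines a point of
$\tM_d(\delta,\kappa)$, and Lemma~\ref{lem.realize} applies.
\end{proof}

\subsection{Proof of Theorems~\ref{th.main} and~\ref{th.top}}\label{proof.main}
Let $m$ be such that $c\le\frac14\eps d$, and recall that $c<160m+3$. By
Proposition~\ref{prop.exist} and Lemma~\ref{lem.closed}, each set $\CZ_\Lambda$
contains an irreducible component of~$\tM$. By Lemma~\ref{lem.structure}, a
component lies in at most $c^{2n}$ of these sets. By Lemma~\ref{lem.inner}, at
most $1/(8\eps)$ components of $\tM$ lie over one component of~$\CM$. Using the
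graphs of \S\ref{s.data}, we find that $\CM$ has at least
\[
8\eps\cdot2^{m(m-1)}c^{-8m}\ge2^{m^2/2}
\]
irreducible components consisting of special curves, the inequality holding for
large~$m$. The choice $m=\lfloor\eps d/700\rfloor$ proves
Theorem~\ref{th.main}(2).

If, in addition, $c^2\le a$, then each set $\CZ_\Lambda$ contains a connected
component of~$\tM$ by Lemma~\ref{lem.thin}, and the same bound holds for the
connected components of~$\CM$. Since $a\ge d/6$, we can take
$m=\lfloor\sqrt d/400\rfloor$. This proves Theorem~\ref{th.main}(1).

For Theorem~\ref{th.top}, assign to a curve the set of the numbers of inner
cusps of all its markings. This set is a topological invariant, and it has at
most $1/(8\eps)$ elements. Take $m=\lfloor\eps d/700\rfloor$ again.
By~\eqref{eq.omega}, a marked curve in $\CZ_\Lambda$ has
$\mathrm{const}+\frac34|\Lambda|$ inner cusps, and $|\Lambda|$ takes more than
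$m(m-1)$ values. Hence, $\CM$ contains curves of at least $8\eps\,m(m-1)$
topological types. \qed

\begin{thebibliography}{99}

\bibitem{AD}
A.~Akyol and A.~Degtyarev, \emph{Geography of irreducible plane sextics},
Proc. Lond. Math. Soc. (3) \textbf{111} (2015), 1307--1337.

\bibitem{CE}
G.~Casnati and T.~Ekedahl, \emph{Covers of algebraic varieties. I},
J. Algebraic Geom. \textbf{5} (1996), 439--460.

\bibitem{Degtyarev}
A.~Degtyarev, \emph{Zariski $k$-plets via dessins d'enfants},
Comment. Math. Helv. \textbf{84} (2009), 639--671.

\bibitem{GLS}
G.-M.~Greuel, C.~Lossen, and E.~Shustin, \emph{Castelnuovo function,
zero-dimensional schemes and singular plane curves},
J. Algebraic Geom. \textbf{9} (2000), 663--710.

\bibitem{GLS.book}
\bysame, \emph{Singular algebraic curves}, Springer, Cham, 2018.

\bibitem{GS}
G.-M.~Greuel and E.~Shustin, \emph{Plane algebraic curves with prescribed
singularities}, arXiv:2008.02640.

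\bibitem{Harris}
J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986),
445--461.

\bibitem{LP}
M.~L\"onne and M.~Penegini, \emph{On Zariski multiplets of branch curves from
surfaces isogenous to a product}, arXiv:1809.09854.

\bibitem{Miranda}
R.~Miranda, \emph{Triple covers in algebraic geometry},
Amer. J. Math. \textbf{107} (1985), 1123--1158.

\bibitem{Mumford}
D.~Mumford, \emph{On the equations defining abelian varieties. I},
Invent. Math. \textbf{1} (1966), 287--354.

\bibitem{Nori}
M.~V.~Nori, \emph{Zariski's conjecture and related problems},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

\bibitem{OSS}
C.~Okonek, M.~Schneider, and H.~Spindler, \emph{Vector bundles on complex
projective spaces}, Birkh\"auser, Boston, 1980.

\bibitem{RS}
P.~Ren and E.~Shustin, \emph{Anti-Zariski pairs}, arXiv:2606.20268.

\bibitem{Shustin}
E.~Shustin, \emph{Real plane algebraic curves with prescribed singularities},
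Topology \textbf{32} (1993), 845--856.

\bibitem{Stromme}
S.~A.~Str\o mme, \emph{Deforming rank two vector bundles on $\mathbf P^2$},
Math. Ann. \textbf{263} (1983), 385--397.

\bibitem{Vakil}
R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation
spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\bibitem{Zariski}
O.~Zariski, \emph{On the problem of existence of algebraic functions of two
variables possessing a given branch curve}, Amer. J. Math. \textbf{51} (1929),
305--328.

\end{thebibliography}

\end{document}
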